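\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{conj}{Inversion of Adjunction}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\codim}{codim}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fj}{\mathfrak j}
\newcommand{\mco}{\mathcal O}
\newcommand{\oth}{\mathbin{\widehat\otimes}}

\title{Inversion of Adjunction for Complete Intersections in Mixed Characteristic}
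\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove the precise inversion of adjunction conjecture for complete intersections of mixed characteristic, in all dimensions and all residue characteristics. The proof uses a space of arcs in which the discrete valuation ring itself varies, built by reduction to the diagonal over the Witt vectors. We deduce that local stability of complete intersection families survives wildly ramified base change, and that log canonical thresholds are subadditive in regular local rings of mixed characteristic.
\end{abstract}
\maketitle

\section*{Introduction}

Let $(S,\fm)$ be an excellent normal $\mathbb Q$-Gorenstein local ring, and let $\fa=\prod\fa_j^{\lambda_j}$ be a formal product of nonzero ideals with real exponents $\lambda_j\ge0$. The singularities of this pair are measured by the minimal log discrepancy
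\[ \mld(S,\fa)=\inf_w\,\bigl(A_S(w)-w(\fa)\bigr), \]
where $w$ runs over the divisorial valuations centered at $\fm$ and $A_S$ is the log discrepancy. The pair is log canonical when this number is nonnegative. Inductive arguments in birational geometry require a comparison with hypersurface sections, and Shokurov and Koll\'ar conjectured that the comparison is exact. For principal divisors their conjecture reads as follows.

\begin{conj}[{\cite[17.3]{FA}}]
If $0\neq g\in\fm$, the ring $S/gS$ is normal, and no $\fa_j$ lies in $gS$, then $\mld(S,g\cdot\fa)=\mld(S/gS,\fa)$.
\end{conj}

Over $\mathbb C$, this was proved with arc spaces by Ein, Musta\c t\u a and Yasuda \cite{EMY} for regular $S$, and by Ein and Musta\c t\u a \cite{EM} for complete intersections. Kawakita \cite{Kaw} proved the statement about log canonicity for all $S$. Over fields of characteristic $p$, Zhu \cite{Zhu} treated thresholds on smooth varieties, and Ishii and Reguera \cite{IR} proved a Mather--Jacobian version that covers complete intersections. In mixed characteristic, log canonicity can be inverted for threefolds of residue characteristic $p>5$ \cite{BMP}. In higher dimension there are results under stronger hypotheses on $S/gS$, such as strong $F$-regularity \cite{MST}. We know of no earlier proof in arbitrary dimension, even for log canonicity and even when $S$ is regular.

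Fix a perfect field $k$ of characteristic $p>0$ and put $W=W(k)$. In the theorems below, residue fields are finitely generated over $k$. Since completion does not change minimal log discrepancies, this covers every point of residue characteristic $p$ on a scheme of finite type over $\mathbb Z$ or over $W$. Rings that are reduced but not normal are allowed, with the conductor counted as a boundary.

\begin{mthm}\label{A}
Let $(S,\fm)$ be a complete local complete intersection and let $g\in\fm$ be a non-zerodivisor such that $S/gS$ is reduced and of positive dimension. If no $\fa_j$ vanishes on a component of $\Spec S/gS$, then
\[ \mld(S,g\cdot\fa)=\mld(S/gS,\fa). \]
\end{mthm}

The obstacle is the lack of a suitable arc space. The Greenberg transform \cite{Gr,LS} parametrizes sections over a fixed discrete valuation ring, and a ring with $p\in\fm^2$ has no sections over $W$ at all.

We get around this with a strategy resembling the one that Skalit \cite{Sk}, building on Serre \cite{Se}, used for intersection multiplicities. He forms a completed tensor product over a discrete valuation ring and cuts by the diagonal ideal. He then passes to tangent cones, where the uniformizer is one more coordinate and the remaining questions concern cones over the residue field. Singular rings are controlled by Noether normalization over the valuation ring.

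We consider the intersection of a ring with a moving curve. Let $R$ be complete and regular, with residue field $k$ and regular parameters $x_i$. For series $x_i(t)=\sum_{j\geq1}[a_{ij}]t^j$ with $a_{ij}$ in a perfect field $K$, consider
\[ V=\bigl(R\oth_W W(K)[[t]]\bigr)\big/\bigl(x_i\otimes1-1\otimes x_i(t)\bigr)_i. \]
Whatever the $a_{ij}$ are, and however ramified $R$ is, $V$ is a discrete valuation ring with uniformizer $t$. So the arcs $R\to V$, with $V$ allowed to vary, form an affine space over $k$ up to perfection. Its first truncation is the tangent cone of $R$, and contact loci are weighted cones in the higher truncations. Each arc $\varphi$ has a codimension $\kappa(\varphi)$ in this space, and these codimensions compute log discrepancies.

\begin{mthm}\label{B}
Let $R$ be a complete regular local ring and let $S=R/(f_1,\dots,f_c)$ be a reduced complete intersection of codimension $c$ and positive dimension. Let $\fa$ be a formal product of ideals of $R$, none vanishing on a component of $\Spec S$. Then
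\[ \mld(S,\fa)=\mld(R,f_1\cdots f_c\cdot\fa)=\inf_{\kappa(\varphi)<\infty}\bigl(\kappa(\varphi)-\ord_\varphi(f_1\cdots f_c\cdot\fa)\bigr). \]
\end{mthm}

The second equality is proved in Section 2.4 and the first in Sections 3.1 and 3.2. Theorem \ref{A} follows at once. No resolution of singularities is used.

Our first application concerns families over a discrete valuation ring $(O,\pi)$. Such a family $S$ is \emph{locally stable} if $(S,\pi)$ is log canonical. In characteristic zero this condition is preserved by base change \cite[Ch.~2]{Ko}, but the usual proof by the Hurwitz formula fails under wild ramification.

\begin{mthm}\label{C}
Let $(O,\pi)$ be a complete discrete valuation ring with residue field $k$. Let $S$ be a complete local complete intersection of dimension at least $2$, flat and local over $O$, with $S/\pi S$ reduced.
\begin{itemize}
\item[(a)] $S$ is locally stable if and only if $S/\pi S$ is log canonical.
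\item[(b)] For every finite totally ramified extension $(O',\pi')$ of $O$, tame or wild, $\mld(S\otimes_OO',\pi')=\mld(S,\pi)$.
\item[(c)] If $S'$ is a second such ring and both have residue field $k$, then $\mld(S\oth_OS',\pi)=\mld(S,\pi)+\mld(S',\pi)$.
\end{itemize}
\end{mthm}

The second application is Serre's dimension inequality, applied to contact loci. Over $\mathbb C$ it goes back to Demailly and Koll\'ar \cite{DK} and to Musta\c t\u a \cite{Mu}.

\begin{mthm}\label{D}
If $\fa$ and $\fb$ are nonzero proper ideals of a complete regular local ring, then $\lct(\fa+\fb)\le\lct(\fa)+\lct(\fb)$.
\end{mthm}

Theorems \ref{C} and \ref{D} are proved in Sections 3.3 and 3.4.

Several ideas are taken from the theory over a field. The relation between codimensions and discrepancies comes from \cite{Mu,EMY,ELM}, and it was obtained without resolution in \cite{Zhu,IR}. Cutting a contact locus down to the arcs of $S$ by Krull's theorem is the method of \cite{EMY,EM}. Recognizing divisorial valuations by a finite projection follows \cite{dFEI}. Ma \cite{Ma} also intersects a ramified regular ring with a ring of Witt vectors over an unramified ambient ring, in his proof of Serre positivity. What we add is the arc space with varying $V$ and a calculus of codimensions on it that needs no derivations. We make no claim beyond complete intersections, where the conjecture is open even over $\mathbb C$.

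\section{Some Remarks on Log Discrepancies}

Except for the targets of arcs, our local rings are Noetherian $W$-algebras with $p$ in the maximal ideal and with residue field finitely generated over $k$. A complete local ring with such a residue field is a $W$-algebra in a unique way. Rings in which $p=0$ are allowed.

\subsection{Divisors}
Let $S$ be a complete reduced Gorenstein local ring of dimension $n\geq1$, with residue field $l$. A \emph{divisor over $S$} is a normalized discrete valuation $w$ on the fraction field of $S/\fp$, for a minimal prime $\fp$, whose ring $\mco_w$ dominates $S/\fp$ and has residual transcendence degree $n-1$ over $l$.

The ring $\mco_w$ is essentially of finite type over $S$ \cite[9.3.2]{HS}. The relative dualizing module $\omega_{\mco_w/S}$ is therefore a fractional ideal $x^{-a}\mco_w$, where $x$ is a uniformizer. We put $A_S(w)=a+1$. This is the usual log discrepancy on the normalization of $S$, with the conductor as boundary.

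For $\fa=\prod\fa_j^{\lambda_j}$, with no $\fa_j$ in a minimal prime, put $w(\fa)=\sum\lambda_jw(\fa_j)$ and
\[ \mld(S,\fa)=\inf_{w,\ q\in\mathbb Z_{\geq1}}q\bigl(A_S(w)-w(\fa)\bigr). \]
The factor $q$ only enforces the usual convention that a negative value is replaced by $-\infty$. We call $(S,\fa)$ \emph{log canonical} if $\mld(S,\fa)\ge0$. For a nonzero proper ideal $\fa$ of a regular ring $R$, we put $\lct(\fa)=\inf_wA_R(w)/w(\fa)$.

\begin{rmk}
Two standard facts connect these definitions with the usual ones; neither enters our proofs. First, an excellent ring and its completion have the same minimal log discrepancies, because normalized blowups of $\fm$-primary ideals commute with completion. Second, log canonicity may be tested at the closed point. Given a divisor with another center and negative log discrepancy, compose it with a divisorial valuation of its residue field centered at $\fm$. On a suitable model the composite has a center of codimension two. After resolving that local ring \cite{Li}, the monomial valuations of weights $(N,1)$ have negative log discrepancy for large $N$.
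\end{rmk}

\subsection{Quadratic Transforms}
Let $(B,\fm_B)$ be regular and let $\varphi\colon B\to V$ be a local map to a discrete valuation ring with $\varphi(\fm_B)\ne0$. Choose $x\in\fm_B$ with $\varphi(x)$ of least order. The \emph{quadratic transform} $B_1$ of $B$ along $\varphi$ is the localization of $B[\fm_B/x]$ at the preimage of the maximal ideal of $V$. It is regular, and the number
\[ d(B)=\dim B+\trdeg_k(B/\fm_B) \]
satisfies $d(B_1)=d(B)$ \cite[15.6]{Mat}. The formula for the canonical sheaf of a blowup gives $\omega_{B_1/B}=(\fm_B^{\dim B-1}B_1)^{-1}$. Hence, for a chain of quadratic transforms $R=R_0\subseteq\dots\subseteq R_N=B$, we have
\[ \omega_{B/R}=\fj^{-1},\qquad \fj=\prod_{i<N}\fm_{R_i}^{\dim R_i-1}B. \]

\begin{lem}\label{adj}
Let $S=R/(f_1,\dots,f_c)$ be as in Theorem \ref{B}, and let $w$ be a divisor over $S$. Some chain of quadratic transforms along $R\to\mco_w$ ends in a ring $B$ that maps onto $\mco_w$. Let $\fh$ be the kernel. There are regular parameters $x,h_1,\dots,h_c$ of $B$ with $\fh=(h_1,\dots,h_c)$, generators $f'_1,\dots,f'_c$ of $(f_1,\dots,f_c)B$, and integers $\alpha_i\geq0$ such that
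\[ f_i'\equiv x^{\alpha_i}h_i \pmod{\fh^2},\qquad A_S(w)=1+w(\fj)-\sum_i\alpha_i. \]
\end{lem}
\begin{proof}
Write an element of $\mco_w$ as $a/b$ with $a,b$ in the image of $R_i$. If $w(b)>0$, both can be divided by a generator of $\fm_{R_i}R_{i+1}$, and $w(b)$ drops. So every element of $\mco_w$ lies in the image of some $R_i$. As $\mco_w$ is essentially of finite type, some $B=R_N$ maps onto it.

Let $\fp$ be the kernel of $R\to\mco_w$. Then $B_\fh=R_\fp$, so $\fh$ has height $c$ and is generated by $c$ regular parameters. Since $S$ is reduced, the map $\mco_w^c\to\fh/\fh^2$ given by the $f_i$ is generically an isomorphism. Its Smith normal form gives the $f'_i$, $h_i$ and $\alpha_i$.

Finally put $I=(f_1,\dots,f_c)$, and compute the dualizing module of $\mco_w$ over $R$ through $B$ and through $S$:
\[ \fj^{-1}\otimes\det(\fh/\fh^2)^\vee=\omega_{\mco_w/S}\otimes\det(I/I^2)^\vee. \]
The two determinants differ by $x^{\sum\alpha_i}$, so $\omega_{\mco_w/S}=x^{\sum\alpha_i}\fj^{-1}\mco_w$.
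\end{proof}

\begin{exmp}
Take $R=W[[x]]$, $f_1=px$, and the branch $p=0$. Then $B=R$, $h_1=p$ and $\alpha_1=1$. So $A_S(w)=0$, as expected for a node.
\end{exmp}

\section{Arcs from Completed Tensor Products}

\subsection{Digits}
Let $V$ be a complete discrete valuation ring with a perfect residue field $K\supseteq k$ and a chosen uniformizer $t$. It is a $W(K)$-algebra, and each element has a unique expansion $\sum_{j\ge0}[a_j]t^j$ with $a_j\in K$. We call $a_j$ the \emph{digit of index $j$}. The digits of $p$ govern the carrying in sums and products.

For a perfect field $L$ between $k$ and $K$, define the subring
\[ \Sigma_m(L)=W(L)[t]+t^{m+1}V,\qquad \Sigma_{-1}(L)=V. \]
For $m\geq 0$, its image in $V/t^{m+1}V$ is local, with nilpotent maximal ideal and residue field $L$. Call $L$ \emph{$m$-stable} if it contains the digits of $p$ of index at most $m$.

\begin{lem}\label{digits}
The field $L$ is $m$-stable if and only if $p\in t\Sigma_{m-1}(L)$. In that case:
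\begin{itemize}
\item[(a)] $\Sigma_m(L)$ is the set of elements whose digits of index $\le m$ lie in $L$.
\item[(b)] If $a,b\in\Sigma_m(L)$ and $e=\ord b\le\min(m,\ord a)$, then $a/b\in\Sigma_{m-e}(L)$.
\end{itemize}
\end{lem}
\begin{proof}
Stability clearly gives $p\in t\Sigma_{m-1}(L)$. Assume this containment. Every element of $W(L)$ is $[a]$ plus a multiple of $p$. So every element of $\Sigma_m(L)$ has the form $[a]+t\sigma$ with $a\in L$ and $\sigma\in\Sigma_{m-1}(L)$. Induction on $m$ gives (a), and (a) applied to $p$ gives stability. For (b), both $a/t^e$ and $b/t^e$ lie in $\Sigma_{m-e}(L)$ by (a), and the second is a unit there.
\end{proof}

\begin{lem}\label{roots}
Let $L$ be $m$-stable and let $F$ be a polynomial with coefficients in $\Sigma_m(L)$. If $\theta\in V$ satisfies $\ord F(\theta)>m$ and $\ord F'(\theta)\le\varepsilon$, then the digits of $\theta$ of index $\le m-\varepsilon$ are algebraic over $L$.
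\end{lem}
\begin{proof}
We may assume $L$ is algebraically closed in $K$. Let $j$ be the index of the first digit outside $L$. Write $\theta=\theta_0+t^j\tau$ with $\theta_0\in W(L)[t]$, so that the residue of $\tau$ is transcendental over $L$. The coefficients of $G(X)=F(\theta_0+t^jX)$ lie in $\Sigma_m(L)$.

Suppose their least order $\nu$ is at most $m$. Their digits of index $\nu$ then form a nonzero polynomial over $L$, so $\ord F(\theta)=\ord G(\tau)=\nu\le m$, a contradiction. Thus $t^{m+1}$ divides $G$, and hence also $G'(\tau)=t^jF'(\theta)$. This gives $j+\varepsilon>m$.
\end{proof}

\subsection{The Codimension of an Arc}
Let $B$ be a regular local ring with residue field $l$. Put $r=\dim B$, $s=\trdeg_kl$ and $d=r+s$.

\begin{defn}
An \emph{arc} on $B$ is a local $W$-algebra map $\varphi\colon B\to V$, for some pair $(V,t)$ as above. We write $\ord_\varphi=\ord\circ\,\varphi$. Let $K_m(B,\varphi)$ be the smallest perfect subfield of $K$ containing the digits of index $\le m$ of all elements of $\varphi(B)$, and put
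\[ \kappa_m(B,\varphi)=d(m+1)-\trdeg_kK_m(B,\varphi). \]
\end{defn}

The field $K_m$ is $m$-stable because $p\in B$. These definitions, and the next lemma, involve only the map $B\to V/t^{m+1}V$. We will also use them for such truncated maps.

Call $z_1,\dots,z_d\in B$ \emph{coordinates} if the following hold.
\begin{itemize}
\item[(i)] The preimage $\fq$ of $\fm_B$ in the polynomial ring $W[z_1,\dots,z_d]$ generates $\fm_B$, and $l$ is finite and separable over the residue field of $\fq$.
\item[(ii)] $p$ lies in the ideal generated by those $z_i$ that belong to $\fm_B$.
\end{itemize}
For example, take regular parameters $x_1,\dots,x_r$ together with lifts $y_1,\dots,y_s$ of a separating transcendence basis of $l/k$. We call such coordinates \emph{adapted}.

\begin{lem}\label{coords}
For any coordinates, $K_m(B,\varphi)$ is the perfect field generated by $l$ and the digits of index $\le m$ of the $\varphi(z_i)$. In particular, it is algebraic over the field generated by $k$ and these digits.
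\end{lem}
\begin{proof}
Let $L$ be the perfect field in question. The local ring $D=W[z]_\fq$ maps into $\Sigma_m(L)$. Choose a monic polynomial over $D$ lifting the minimal polynomial of a primitive element of $l$ over the residue field of $D$. By Hensel's lemma it has a root $\theta$ in $B/\fm_B^{m+1}$ lifting that element, and by (i) this root generates $B/\fm_B^{m+1}$ over $D$. The image of $\theta$ in $V/t^{m+1}V$ is the unique root with its residue. Hensel's lemma finds that root in the image of $\Sigma_m(L)$. Hence $\varphi(B)\subseteq\Sigma_m(L)$.

If $z_i\in\fm_B$, then $\varphi(z_i)\in t\Sigma_{m-1}(L)$. So (ii) gives $p\in t\Sigma_{m-1}(L)$, and Lemma \ref{digits}(a) finishes the proof.
\end{proof}

Thus $\trdeg K_m$ grows by at most $d$ at each step, and $\kappa_m$ is nondecreasing. Its limit $\kappa(B,\varphi)\in\mathbb N\cup\{\infty\}$ is the \emph{codimension} of $\varphi$. Counting the digits of adapted coordinates that are forced to vanish, we get
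\[ \kappa(B,\varphi)\ \ge\ \ord_\varphi x_1+\dots+\ord_\varphi x_r \tag{2.A} \]
for every regular system of parameters.

\subsection{Cutting by the Diagonal}
Fix adapted coordinates $z=(x,y)$ on $B$.

\begin{prop}\label{exist}
Let $K\supseteq l$ be perfect, and let $a_{ij}\in K$ be arbitrary for $1\le i\le d$ and $j\ge1$. There is an arc with residue field $K$ such that $\varphi(z_i)$ has digit $a_{ij}$ at each index $j\geq1$. In particular, for any positive integers $e_1,\dots,e_r$ there is an arc with $\ord_\varphi x_i=e_i$ and $\kappa(B,\varphi)=\sum e_i$.
\end{prop}
\begin{proof}
Let $C$ be the completion of the unramified local extension of $W[y]_{(p)}$ with residue field $l$. By Hensel's lemma $C$ maps to $\widehat B$, and $C[[X_1,\dots,X_r]]\to\widehat B$, $X_i\mapsto x_i$, is onto. Write $p=G(x)$ with $G\in(X_1,\dots,X_r)$. The ring $C[[X]]/(p-G)$ is regular of dimension $r$, so it equals $\widehat B$.

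Send the $i$th coordinate to $[\bar z_i]+\sum_{j\ge1}[a_{ij}]t^j$, where $\bar z_i\in l$ is the residue of $z_i$. By Hensel's lemma again, this defines a map $C[[X]]\to W(K)[[t]]$. It takes $G$ to a multiple $th$ of $t$. Therefore
\[ V=\widehat B\otimes_{C[[X]]}W(K)[[t]]=W(K)[[t]]/(p-th) \]
is a discrete valuation ring with uniformizer $t$, and $B\to V$ is the required arc. For the last claim, let the digits of $x_i$ below index $e_i$ vanish and let all other $a_{ij}$ be independent variables. Then apply Lemma \ref{coords}.
\end{proof}

When $l=k$, this $V$ is the quotient by the diagonal ideal displayed in the introduction.

Now let $R$ be complete and regular, with the same notation. Let $P_m$ be the perfection of $l[a_{ij}:1\le i\le d,\ 1\le j\le m]$, and put $P=\bigcup P_m$, $J_m=\Spec P_m$ and $J=\Spec P$. An arc gives a point of $J$ through the digits of the $\varphi(z_i)$. Every point of $J$ comes from an arc, by Proposition \ref{exist}.

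The space $J_m$ is homeomorphic to $\mathbb A_l^{dm}$. Each function on it has a power that is a polynomial, so Krull's height theorem applies to it.

\begin{prop}\label{jets}
For $f\in R$ and $m\ge0$, the digit of index $m$ of $\varphi(f)$ is the value at $\varphi$ of a fixed element of $P_m$. Consequently, finitely many conditions $\ord_\varphi\fa_j\ge n_j$ with $n_j\le m+1$ define a closed subset of $J_m$. Every irreducible component of such a subset contains the origin.
\end{prop}
\begin{proof}
The recipe of Proposition \ref{exist} gives a map from $C[[X]]$ to the ring $W(P_m)[t]/(p^{m+1},t^{m+1})$. It induces a map from $R$ to the quotient $\Lambda$ of this ring by $p-G$. Since $p\in t\Lambda$, the image of $f$ can be written as $\sum_{j\le m}[b_j]t^j$ with $b_j\in P_m$.

The digits of an arc define a map $W(P_m)[t]/(p^{m+1},t^{m+1})\to V/t^{m+1}V$. Its composite with the map from $C[[X]]$ agrees with $\varphi$ on the coordinates and on $l$. By the uniqueness in Hensel's lemma it agrees with $\varphi$ everywhere. So $b_m$ is the required function.

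Replacing $t$ by $[\lambda]^{-1}t$ multiplies $a_{ij}$ by $\lambda^j$ and does not change $\ord_\varphi$. The closed subsets in question are therefore stable under an action of $\mathbb G_m$ with positive weights. So are their components, which must then contain the origin.
\end{proof}

By Lemma \ref{coords}, $\kappa_m(R,\varphi)$ is $\dim R$ plus the codimension in $J_m$ of the closure of the image of $\varphi$. So if $Z\subseteq J_m$ is closed and irreducible, every arc lying over $Z$ satisfies
\[ \kappa(R,\varphi)\ge\dim R+\codim Z. \tag{2.B} \]
Equality holds for the \emph{generic arc over $Z$}, that is, the generic point of the preimage of $Z$ in $J$.

\begin{exmp}
For $R=W$ and $z_1=p$, the space $J$ parametrizes the possible expansions of $p$, and hence all pairs $(V,t)$. The origin corresponds to $k[[t]]$. Fixing a point of this space is what leads to the Greenberg transform.
\end{exmp}

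\subsection{Passage to the Blowup}
The next result replaces the change of variables formula of motivic integration.

\begin{prop}\label{blowup}
Let $\varphi$ be an arc on $B$ with $e=\ord_\varphi\fm_B<\infty$, and let $B_1$ be the quadratic transform along $\varphi$. Then
\[ \kappa(B,\varphi)=\kappa(B_1,\varphi)+(\dim B-1)e. \]
\end{prop}
\begin{proof}
Choose adapted coordinates with $\ord_\varphi x_1=e$, and put $x'_i=x_i/x_1$ for $2\le i\le r$. Then $(x_1,x',y)$ are coordinates on $B_1$. Indeed, $B_1/x_1B_1$ is a localization of $l[x']$, which is essentially \'etale over $k[x',y]$, and $p\in x_1B_1$. Write $K_m=K_m(B,\varphi)$ and $K'_m=K_m(B_1,\varphi)$, and let $m\ge e$.

By Lemma \ref{digits}(b), the digits of $\varphi(x'_i)$ of index $\le m-e$ lie in $K_m$. There remain $e$ digits for each $i$, so Lemma \ref{coords} gives $\trdeg K'_m\le\trdeg K_m+(r-1)e$. Hence
\[ \kappa_m(B,\varphi)\le\kappa_m(B_1,\varphi)+(r-1)e. \]

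Conversely, let $L$ be the perfect field generated by $K'_{m-e}$ and the digits of $\varphi(x_1),\varphi(y_1),\dots,\varphi(y_s)$ of indices $m-e+1,\dots,m$. It is $(m-e)$-stable. Both $\varphi(x_1)/t^e$ and $\varphi(x'_i)$ lie in $\Sigma_{m-e}(L)$, and so does their product $\varphi(x_i)/t^e$. Thus the digits of $\varphi(x_i)$ of index $\le m$ lie in $L$, and $K_m\subseteq L$ by Lemma \ref{coords}. This gives $\trdeg K_m\le\trdeg K'_{m-e}+(s+1)e$, that is,
\[ \kappa_m(B,\varphi)\ge\kappa_{m-e}(B_1,\varphi)+(r-1)e. \]
Now let $m\to\infty$.
\end{proof}

Along a chain of quadratic transforms from $R$ to $B$, we obtain
\[ \kappa(R,\varphi)=\kappa(B,\varphi)+\ord_\varphi\fj \tag{2.C} \]
for every arc on $B$ with $\ord_\varphi\fj<\infty$ and nonzero on each $\fm_{R_i}$.

\begin{thm}\label{regular}
Let $R$ be a complete regular local ring of positive dimension.
\begin{itemize}
\item[(a)] If $\kappa(R,\varphi)<\infty$, then $\varphi$ is injective and $\ord_\varphi=qv$ for a divisor $v$ over $R$ and an integer $q\geq1$. Moreover $qA_R(v)\le\kappa(R,\varphi)$.
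\item[(b)] For every divisor $v$ and every $q\ge1$ there is an arc with $\ord_\varphi=qv$ and $\kappa(R,\varphi)=qA_R(v)$.
\end{itemize}
Consequently $\mld(R,\fa)=\inf\bigl(\kappa(R,\varphi)-\ord_\varphi\fa\bigr)$, the infimum being over arcs of finite codimension.
\end{thm}
\begin{proof}
(a) By (2.A), an arc of finite codimension does not kill the maximal ideal. So we may form successive quadratic transforms along $\varphi$. By Proposition \ref{blowup} the codimension stays finite, and it drops whenever the ring has dimension at least $2$. The process therefore reaches a discrete valuation ring $B$. Since $d(B)=d(R)$, its valuation $v$ is a divisor over $R$. Put $q=\ord_\varphi\fm_B$. Then $\ord_\varphi=qv$, and (2.A) and (2.C) give $\kappa(R,\varphi)\ge q+qv(\fj)=qA_R(v)$.

(b) Lemma \ref{adj} with $c=0$ gives a chain ending in $B=\mco_v$. Take an arc on $B$ with $\ord_\varphi\fm_B=\kappa(B,\varphi)=q$, as in Proposition \ref{exist}, and apply (2.C).
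\end{proof}

\section{Inversion of Adjunction}

Let $R$, $S$ and $\fa$ be as in Theorem \ref{B}. Put $I=(f_1,\dots,f_c)$, $f=f_1\cdots f_c$ and $d=d(R)$. Theorem \ref{regular} gives the second equality of Theorem \ref{B}. It remains to prove $\mld(S,\fa)=\mld(R,f\cdot\fa)$, and we may assume $c\ge1$.

\subsection{From Divisors over $S$ to Arcs on $R$}
\begin{prop}\label{easy}
$\mld(R,f\cdot\fa)\le\mld(S,\fa)$.
\end{prop}
\begin{proof}
Let $w$ be a divisor over $S$, let $q\ge1$, and take the data of Lemma \ref{adj}. For large $M$, Proposition \ref{exist} gives an arc $\varphi$ on $B$ with
\[ \ord_\varphi x=q,\qquad\ord_\varphi h_i=M-q\alpha_i,\qquad\kappa(B,\varphi)=q+\sum_i(M-q\alpha_i). \]
A fixed $b\in B\setminus\fh$ is a unit times $x^{w(b)}$ modulo $\fh$, so $\ord_\varphi b=qw(b)$ once $M$ is large. Hence we may assume that $\ord_\varphi$ equals $qw$ on $\fj$, on $\fa$, and on the maximal ideals of the chain. We may also assume $\ord_\varphi\fh^2\ge M$. Then each $f'_i$, and hence each $f_i$, has order at least $M$. By (2.C) and Lemma \ref{adj}, $\kappa(R,\varphi)=qA_S(w)+cM$. Therefore
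\[ \kappa(R,\varphi)-\ord_\varphi(f\cdot\fa)\le q\bigl(A_S(w)-w(\fa)\bigr), \]
and Theorem \ref{regular} applies.
\end{proof}

\subsection{From Arcs on $R$ to Divisors over $S$}
\begin{prop}\label{hard}
Let $\varphi_0$ be an arc on $R$ of finite codimension, and put $\beta=\kappa(R,\varphi_0)-\ord_{\varphi_0}f$. There are a divisor $w$ over $S$ and an integer $q\ge1$ such that
\[ qA_S(w)\le\beta\qquad\text{and}\qquad qw(\fa_j)\ge\ord_{\varphi_0}\fa_j\quad\text{for all }j. \]
\end{prop}
\begin{proof}
\textbf{Step 1:} (\emph{A Noether normalization.})
Fix a minimal prime $\fp$ of $I$. The complete domain $R/\fp$ is finite over a complete regular subring $T$ with the same residue field, such that the extension of fraction fields is separable. If $p\notin\fp$, take a power series ring over a Cohen ring \cite[29.4]{Mat}. If $p\in\fp$, this is the Cohen--Gabber theorem \cite[7.1]{GO}. Note that $d(T)=d-c$.

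Let $z_1,\dots,z_d$ be adapted coordinates on $R$. The minimal polynomial of $z_i$ modulo $\fp$ over the fraction field of $T$ is separable and has coefficients in $T$. Lift it to $F_i\in R[X]$. Then $F_i(z_i)\in\fp$ and $F'_i(z_i)\notin\fp$. As $S$ is reduced, some $b\notin\fp$ satisfies $b\fp\subseteq I$. Put
\[ \delta=b\prod_iF_i'(z_i)\notin\fp. \]

\textbf{Step 2:} (\emph{An arc on $S$ and its approximations.})
The orders $e_i=\ord_{\varphi_0}f_i$ and $n_j=\ord_{\varphi_0}\fa_j$ are finite by Theorem \ref{regular}. Choose $m_0$ larger than all of them. Let $Z\subseteq J_{m_0}$ be a component, containing the image of $\varphi_0$, of the locus
\[ \ord f_i\ge e_i\ \ (1\le i\le c),\qquad\ord\fa_j\ge n_j\ \ (\text{all }j). \]
For $m_0<M\le\infty$, let $Y_M\subseteq J$ be the closed set of arcs over $Z$ with $\ord I\ge M$.

The domain $R/\fp$ is dominated by a discrete valuation ring. Enlarging that ring, we may take it to be complete with perfect residue field \cite[29.1]{Mat}. Now adjoin a root of its uniformizer, of order greater than $m_0$, and use this root as $t$. We get an arc $\psi_0$ with kernel $\fp$ whose image in $J_{m_0}$ is the origin. By Proposition \ref{jets} the origin lies in $Z$, so $\psi_0\in Y_\infty$.

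Let $\psi$ be the generic point of a component of $Y_\infty$ containing $\psi_0$. Then $\varepsilon=\ord_\psi\delta\le\ord_{\psi_0}\delta$ is finite. Since $\delta\fp\subseteq I$, it follows that $\psi(\fp)=0$.

For finite $M$, let $\varphi_M$ be the generic point of a component of $Y_M$ containing $\psi$. The set $Y_M$ is cut out of the irreducible preimage of $Z$ by $\sum(M-e_i)$ functions on $J_{M-1}$. Krull's theorem and (2.B) give
\[ \kappa(R,\varphi_M)\le\kappa(R,\varphi_0)+\sum_i(M-e_i)=\beta+cM. \tag{3.A} \]

We claim that, for fixed $m$, the arcs $\varphi_M$ and $\psi$ have the same image in $J_m$ for all large $M$. View the points of $J$ as primes of $P$, so that $\varphi_M\subseteq\psi$. The prime $\psi\cap P_m$ is the radical of an ideal with finitely many generators $u_1,\dots,u_N$. The defining ideal of $Y_\infty$ is the increasing union of the defining ideals of the $Y_M$, and $\psi$ is minimal over it. So for large $M$, a power of each $u_i$ lies in the defining ideal of $Y_M$ localized at $\psi$. Then $u_i\in\varphi_M$, which proves the claim.

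\textbf{Step 3:} (\emph{The arc $\psi$ is divisorial.})
Fix $m\ge\varepsilon$. Take $M>m+2\varepsilon+1$ so large that $\varphi_M$ and $\psi$ agree in $J_m$. Then $\ord_{\varphi_M}\delta=\varepsilon$, so $\ord_{\varphi_M}\fp\ge M-\varepsilon$. Thus $\varphi_M$ induces a map $T\to V/t^{M-\varepsilon}V$, whose digits of index $\le m$ are those of $\psi|_T$. Put $L=K_{M-\varepsilon-1}(T,\varphi_M)$. By Lemma \ref{coords},
\[ \trdeg_kL\le\trdeg_kK_m(T,\psi)+(d-c)(M-1-m). \]

The field $L$ is $(M-\varepsilon-1)$-stable, and the coefficients of $\varphi_M(F_i)$ lie in $\Sigma_{M-\varepsilon-1}(L)$. Also $F_i(z_i)$ has order at least $M-\varepsilon$ along $\varphi_M$, while $F'_i(z_i)$ has order at most $\varepsilon$. By Lemma \ref{roots}, the digits of $\varphi_M(z_i)$ of index $<M-2\varepsilon$ are algebraic over $L$. Hence
\[ \trdeg_kK_{M-1}(R,\varphi_M)\le\trdeg_kL+2d\varepsilon. \]
Combining the two estimates with (3.A) gives
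\[ \beta+cM\ \ge\ dM-\trdeg_kK_{M-1}(R,\varphi_M)\ \ge\ cM+\kappa_m(T,\psi)-2d\varepsilon. \]
So $\kappa_m(T,\psi)\le\beta+2d\varepsilon$ for all $m$.

By Theorem \ref{regular}, $\psi$ is injective on $T$ and induces a multiple of a divisor over $T$. Since $R/\fp$ is a domain finite over $T$, the arc $\psi$ is injective on $R/\fp$. Its valuation has the same residual transcendence degree as its restriction to $T$. Therefore $\ord_\psi=qw$ for a divisor $w$ over $S$. As $\psi$ lies over $Z$, we have $qw(\fa_j)\ge n_j$.

\textbf{Step 4:} (\emph{The log discrepancy of $w$.})
Take the data of Lemma \ref{adj} for $w$. The ring $B$ is a localization of an algebra $R[b_1/b_0,\dots,b_N/b_0]$ with $b_i\in R$ and $b_0\notin\fp$. Put $e=\ord_\psi b_0$.

Suppose $\varphi_M$ and $\psi$ agree in $J_m$ with $m\ge e$. Then $\varphi_M$ extends to this algebra. For both arcs, the residue of $b_i/b_0$ is the ratio of the digits of index $e$ of $b_i$ and $b_0$. So the two arcs have the same center, and $\varphi_M$ is an arc on $B$.

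Every element of $B$ is a fraction of elements of $R$ with denominator outside $\fp$. Taking $m$ large, and then $M$ large, we may therefore assume
\[ \ord_{\varphi_M}x=q,\qquad\ord_{\varphi_M}\fj=qw(\fj),\qquad H:=\ord_{\varphi_M}\fh>q\max_i\alpha_i. \]
The number $H$ is finite because $\varphi_M$ has finite codimension. Each $f'_i$ has order at least $M$, so the congruence in Lemma \ref{adj} gives
\[ q\alpha_i+\ord_{\varphi_M}h_i\ge\min(M,2H)\qquad(1\le i\le c). \]
For an index with $\ord_{\varphi_M}h_i=H$, the left side is less than $2H$. Hence $M<2H$, and $\ord_{\varphi_M}h_i\ge M-q\alpha_i$ for every $i$. Now (2.A), (2.C) and Lemma \ref{adj} yield
\[ \kappa(R,\varphi_M)\ge q+\sum_i(M-q\alpha_i)+qw(\fj)=qA_S(w)+cM. \]
Comparison with (3.A) gives $qA_S(w)\le\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Proposition \ref{hard} and Theorem \ref{regular} give $\mld(S,\fa)\le\mld(R,f\cdot\fa)$. Proposition \ref{easy} is the reverse inequality.
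\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The ring $S$ is reduced because $S/gS$ is. Write $S=R/(f_1,\dots,f_c)$, and lift $g$ and the $\fa_j$ to $R$. Theorem \ref{B} applies both to $S$ and to $S/gS$. It identifies each side with $\mld(R,f_1\cdots f_c\,g\cdot\fa)$.
\end{proof}

We also obtain Shokurov's conjectured upper bound for these rings.

\begin{cor}
If $S$ is a complete reduced complete intersection of dimension $n\ge1$ and embedding dimension $n+c$, then $\mld(S)\le n-c$. In particular $\mld(S)\le n$, and $\mld(S)>n-1$ only if $S$ is regular.
\end{cor}
\begin{proof}
Choose a presentation with $\dim R=n+c$, so that each $f_i$ lies in $\fm_R^2$. The $\fm_R$-adic valuation has log discrepancy $n+c$ and takes a value at least $2c$ on $f$. Apply Theorem \ref{B}.
\end{proof}

\subsection{Families over a Discrete Valuation Ring}
Let $J_m(S)\subseteq J_m$ be the locus where $\ord I>m$.

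\begin{prop}\label{limit}
If $S$ has residue field $k$ and dimension $n$, then
\[ \mld(S)=\lim_{m\to\infty}\bigl(n(m+1)-\dim J_m(S)\bigr). \]
\end{prop}
\begin{proof}
For positive integers $e_1,\dots,e_c$, put
\[ \gamma(e)=\dim R+\codim\{\ord f_i\ge e_i\text{ for all }i\}-\sum_ie_i. \]
By Theorem \ref{B} and (2.B), $\mld(S)=\inf_e\gamma(e)$. Increasing one $e_i$ by $1$ imposes one equation. That equation holds at the origin, which lies on every component. So $\gamma$ does not increase, by Krull's theorem. The infimum is thus the limit along $e_1=\dots=e_c=m+1$, where $\gamma(e)=n(m+1)-\dim J_m(S)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Theorem \ref{A} gives $\mld(S,\pi)=\mld(S/\pi S)$, and hence (a). The ring $S\otimes_OO'$ is a complete intersection, flat over $O'$, with the same special fiber as $S$. This gives (b).

In (c), the ring $S\oth_OS'$ is a complete intersection, flat over $O$. Its special fiber $(S/\pi S)\oth_k(S'/\pi S')$ is reduced because $k$ is perfect \cite[7.5.7]{EGA}. Present the two factors as quotients of power series rings over $k$. For such rings $V=K[[t]]$, and digits are ordinary coefficients. So $J_m$ of the completed tensor product is the product of the two spaces $J_m$. Now apply Proposition \ref{limit} and Theorem \ref{A}.
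\end{proof}

\subsection{Log Canonical Thresholds}
\begin{proof}[Proof of Theorem \ref{D}]
Let $v$ and $v'$ be divisors over the regular ring $R$, and let $N$ be a common multiple of $v(\fa)$ and $v'(\fb)$. Theorem \ref{regular}(b) and (2.B) give components $Z$ of $\{\ord\fa\ge N\}$ and $Z'$ of $\{\ord\fb\ge N\}$ in $J_N$ with
\[ \dim R+\codim Z\le N\frac{A_R(v)}{v(\fa)},\qquad\dim R+\codim Z'\le N\frac{A_R(v')}{v'(\fb)}. \]
They meet at the origin. By reduction to the diagonal in affine space \cite{Se}, $Z\cap Z'$ has a component of codimension at most $\codim Z+\codim Z'$. The generic arc $\varphi$ over this component has $\ord_\varphi(\fa+\fb)\ge N$. Theorem \ref{regular}(a) then gives
\[ \lct(\fa+\fb)\le\frac{\kappa(R,\varphi)}N\le\frac{A_R(v)}{v(\fa)}+\frac{A_R(v')}{v'(\fb)}. \]
Take the infimum over $v$ and $v'$.
\end{proof}

\begin{cor}
If $f,g\in\fm_R$ are nonzero and $f\equiv g\pmod{\fm_R^N}$, then $|\lct(f)-\lct(g)|\le(\dim R)/N$.
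\end{cor}
\begin{proof}
We have $\lct(f)\le\lct(gR+\fm_R^N)\le\lct(g)+(\dim R)/N$, and symmetrically.
\end{proof}

\end{document}
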